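\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Log}{\mathfrak L}
\newcommand{\Wb}{\overline W}
\newcommand{\VV}{\mathcal V}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\pr}{\partial}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

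\title[The Euler product and its range]
{Closed orbits of gradients of Morse forms: the Euler product and its range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Kupka--Smale gradient of a Morse form on a closed manifold $M$ has a torsion, which lies in the Whitehead group of the Novikov ring of $\pi_1(M)$. We show that this torsion itself, and not only its abelianization or its trace, equals the Euler product over the prime closed orbits. We then determine all its possible values when $\dim M\geq4$. In particular, every integral power series with constant term $1$ is the Lefschetz zeta function of a gradient of a circle-valued Morse map, and the exponential growth conjecture fails for smooth gradients. The bound on the dimension is sharp: for $\dim M\leq3$ the zeta function and the Novikov incidence coefficients are always meromorphic in the unit disc.
\end{abstract}
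\maketitle

\section{Introduction}

This paper is about two invariants of the gradient flow of a closed $1$-form: the torsion of its Novikov complex and the series which counts its closed orbits. We first fix the notation and review what is known about them. The new results are stated in Subsection \ref{su:results}.

\subsection{The Novikov complex and its torsion}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $m$, let $G=\pi_1(M)$, and let $\omega$ be a Morse form in a non-zero class $\xi\in H^1(M;\R)$. An \emph{$\omega$-gradient} is a $C^\infty$ vector field $v$ such that $\omega(v)>0$ away from the zeros of $\omega$, and near each zero there are coordinates $(x,y)\in\R^k\times\R^{m-k}$ with
$$\omega=d(|y|^2-|x|^2),\qquad v=(-x,y).$$
Trajectories and closed orbits are always those of $-v$. The \emph{action} of a path $\gamma$ is $\nu(\gamma)=-\int_\gamma\omega$. It defines a homomorphism $\nu=-\xi:G\to\R$. The \emph{ascending manifold} $A(p)$ of a zero $p$ consists of the points whose trajectory converges to $p$; the descending manifold is defined by reversing time. The gradient is \emph{transverse} if all ascending manifolds are transverse to all descending ones. It is \emph{Kupka--Smale} if, in addition, all its closed orbits are hyperbolic.

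The Novikov ring $\Lambda$ consists of the series $\sum a_gg$, with $a_g\in\Z$, which have finitely many terms with $\nu(g)\leq c$ for each $c\in\R$. Let $\Lambda_c$ and $\Lambda_+$ be the sets of series supported in $\{\nu\geq c\}$ and $\{\nu>0\}$ respectively. The elements of the group $1+\Lambda_+$ are called \emph{Witt vectors}. Their image in
$$\Wh(G,\xi)=K_1(\Lambda)/\{\pm g\mid g\in G\}$$
is denoted by $\Wb$. We write these groups multiplicatively.

A transverse gradient defines the Novikov complex $C_*(\omega,v)$, which is freely generated over $\Lambda$ by the zeros of $\omega$ \cite{No}. Choose a smooth triangulation $\Delta$ of $M$ transverse to the ascending manifolds. Intersection numbers in the universal covering give a chain equivalence (see \cite{Sc2})
\begin{equation}\label{f:phi}
\varphi:\Lambda\otimes_{\Z G}C^\Delta_*(\widetilde M)\to C_*(\omega,v),\qquad
\varphi(\sigma)=\sum_{\ind p=\dim\sigma}\big(\sigma\cdot A(p)\big)\,p .
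\end{equation}
We denote its torsion by $\tau(v)\in\Wh(G,\xi)$.

\subsection{Eta function and logarithm}

Let $\Gamma$ be the set of conjugacy classes of $G$ on which $\nu>0$. Define $\widehat{\Z\Gamma}$ and $\widehat{\Q\Gamma}$ by the same finiteness condition as $\Lambda$, and write $a\mapsto\{a\}$ for the projection $\Lambda_+\to\widehat{\Z\Gamma}$. The \emph{eta function} of a Kupka--Smale gradient is
\begin{equation}\label{f:eta}
\eta(-v)=\sum_\gamma\frac{\varepsilon(\gamma)}{\mu(\gamma)}\{g_\gamma\}\in\widehat{\Q\Gamma}.
\end{equation}
The sum runs over all closed orbits. Here $g_\gamma\in G$ represents the free homotopy class of $\gamma$, the number $\mu(\gamma)$ is its multiplicity, and $\varepsilon(\gamma)$ is the sign of $\det(1-P)$ for its linearized Poincar\'e map $P$. The \emph{logarithm} of \cite{Pa3,Sc1} is the homomorphism
$$\Log:\Wb\to\widehat{\Q\Gamma},\qquad \Log(1-a)=-\sum_{n\geq1}\frac{\{a^n\}}n .$$

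\subsection{The abelian case}

Suppose that $\omega=df$ for a Morse map $f:M\to S^1$ in an indivisible class, and let $\bar M$ be the corresponding infinite cyclic covering. The substitution $g\mapsto t^{\nu(g)}$ maps $\Lambda$ to $\Z((t))$. It maps $\eta(-v)$ to the logarithm of the \emph{Lefschetz zeta function} $\zeta_L(-v)\in1+t\Z[[t]]$. After the work of Hutchings and Lee \cite{HL} on the acyclic case and his own work \cite{Pa2} on $C^0$-generic gradients, Pajitnov proved the formula
\begin{equation}\label{f:paj}
w(M,f,v)=\zeta_L(-v)^{-1}
\end{equation}
for all Kupka--Smale gradients \cite[Theorem B]{Pa4}. The left side is the torsion over $\Z((t))$ of a canonical chain equivalence, which goes in the direction opposite to \eqref{f:phi}.

\subsection{The non-abelian case}

The most general form of \eqref{f:paj} known to us is due to Sch\"utz. We use it throughout.

\begin{theo}[{\cite[Theorem 1.1]{Sc2}}]\label{t:sch}
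For every transverse gradient $v$ of a Morse form, the torsion $\tau(v)$ lies in $\Wb$, and its Dennis trace equals the non-commutative zeta function $\zeta(-v)$ defined in \cite{Sc2}. The logarithm $\Log$ factors through the Dennis trace, and for a Kupka--Smale gradient $\Log(\tau(v))=\eta(-v)$.
\end{theo}

This computes a trace of the torsion, and it leaves two questions. Do the closed orbits determine the torsion itself? Which values can the two sides of the formula take?

On the second question, Sch\"utz \cite[\S7]{Sc3} showed that every Witt vector can be realized \emph{approximately}, that is, modulo terms of arbitrarily large action, provided that $m\geq6$ and $\xi$ is controlled $1$-connected. Exact realization is tied to Novikov's exponential growth conjecture. It predicts that the incidence coefficients of the Novikov complex over $\Z((t))$ have a positive radius of convergence, possibly under an assumption of analyticity or general position (see \cite{Pa1,Pa2}). They are rational functions for $C^0$-generic gradients \cite{Pa1}, and the radius can be arbitrarily small \cite[Appendix 2]{Pa5}. Burghelea and Haller \cite{BH} conjectured that the descending manifolds of \emph{every} transverse gradient have at most exponential volume growth. By \cite[Theorem 3]{BH}, this would make the radius always positive.

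\subsection{Statement of results}\label{su:results}

For a prime hyperbolic closed orbit $\gamma$, let $u(\gamma)$ be the number of eigenvalues of $P$ outside the unit circle, and let $o(\gamma)=\pm1$ be the sign of their product.

\begin{thmA}
The logarithm $\Log$ is injective on $\Wb$. Thus, for every transverse gradient, $\tau(v)$ is the only element of $\Wb$ with Dennis trace $\zeta(-v)$. For every Kupka--Smale gradient the equality
\begin{equation}\label{f:euler}
\tau(v)=\prod_{\gamma\ \mathrm{prime}}\big(1-o(\gamma)\,g_\gamma\big)^{(-1)^{u(\gamma)+1}}
\end{equation}
holds in $\Wh(G,\xi)$, for any enumeration of the prime closed orbits and any choice of the representatives $g_\gamma$.
\end{thmA}

The infinite product is formed in $\Lambda$ and then mapped to $\Wh(G,\xi)$. To describe its possible values we need a definition.

\begin{defi}
Let $\Pi\subset G$ be a semigroup generated by finitely many elements of positive action. A Witt vector of the form $1+\sum_{g\in\Pi}a_gg$ is said to be \emph{supported on $\Pi$}. An element of $\Wb$ is \emph{of finite type} if it is represented by a Witt vector supported on some such $\Pi$.
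\end{defi}

No bound is imposed on the integers $a_g$. For $G=\Z$ every element of $\Wb$ is of finite type. For $G=\Z^2$ with generators $s,t$ of action $0,1$, the element $1+\sum_{n\geq1}s^{n^2}t^n$ is not.

\begin{thmB}
Let $\xi\in H^1(M;\R)$ be any non-zero class.
\begin{enumerate}
\item The torsion of every Kupka--Smale gradient of a Morse form in $\xi$ is of finite type.
\item If $m\geq4$, every element of finite type is such a torsion. More precisely, for every $\Pi$ there are a Morse form $\omega\in\xi$ and an $\omega$-gradient $v_0$ with the following property. Every Witt vector supported on $\Pi$ represents the torsion of Kupka--Smale $\omega$-gradients arbitrarily $C^\infty$-close to $v_0$.
\item If $m\leq3$, some element of finite type is not such a torsion.
\end{enumerate}
\end{thmB}

\begin{coro}\label{c:main}
Let $m\geq4$. Every indivisible class in $H^1(M;\Z)$ contains a Morse map $f:M\to S^1$ such that every series in $1+t\Z[[t]]$ is the common value of the two sides of \eqref{f:paj} for some Kupka--Smale $f$-gradient.

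If $H_*(\bar M;\Q)$ is finite-dimensional, for instance if $M=S^1\times S^{m-1}$, then one of these gradients has an incidence coefficient with radius of convergence zero.
\end{coro}

The conjecture of Burghelea and Haller is therefore false in every dimension $m\geq4$, and so is the exponential growth conjecture for smooth Kupka--Smale gradients. In lower dimensions the exponential growth conjecture holds in a strong form. Let $\PP\subset\Z[[t]]$ be the ring of series whose coefficients grow at most polynomially, and let $\FF\subset\Q((t))$ be its field of fractions.

\begin{thmC}
Let $m\leq3$, let $f:M\to S^1$ be a Morse map in an indivisible class, and let $v$ be a transverse $f$-gradient. Then all incidence coefficients of the Novikov complex over $\Z((t))$ belong to $\FF$. If $v$ is Kupka--Smale, then also $\zeta_L(-v)\in\FF$. In particular, these series converge in a punctured neighborhood of $0$ and extend meromorphically to the unit disc.
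\end{thmC}

We do not determine the exact set of torsions for $m=3$. Nor do we decide the exponential growth conjecture for analytic or for $C^\infty$-generic gradients when $m\geq4$.

Here is an outline of the proofs. Theorem A follows from Theorem \ref{t:sch} and the fact that a Witt vector with zero logarithm is a \emph{finite} product of commutators. Theorem B uses \emph{flat loops}, which are arcs of homoclinic trajectories at a zero of index $2$. By arbitrarily small perturbations one can multiply flat loops, and one can trade a flat loop for any number of closed orbits of either sign. The coefficients of the eta function can then be prescribed one level at a time. For Theorem C we follow curves in the level surfaces down the flow and obtain a finite linear system over $\PP$ for the incidence coefficients.

\subsection{Related work}

For circle-valued maps, the product \eqref{f:euler} was introduced by Kitayama \cite{Ki}. He works in a quotient which identifies elements that agree to every finite order, and he proves a torsion formula there over certain skew fields. Theorem A needs no such quotient. For twisted power series rings, Sheiham \cite{Sh} describes the Witt vector part of $K_1$ by generators and relations. The successive approximation in Proposition \ref{p:comm} is modelled on Serre's argument for commutator subgroups of finitely generated pro-$p$ groups. Part (1) of Theorem B is akin to the conical support property of \cite{Pa5}.

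The change of the zeta function at a generic homoclinic bifurcation is studied by Hutchings \cite{Hu}. Laudenbach and Moraga Ferr\'andiz \cite{LM} show that a homoclinic trajectory in a class $g$ can produce one in the class $g^2$; Proposition \ref{p:mult} is a relative of this doubling. The idea of obtaining fast growth from very degenerate tangencies comes from Gonchenko, Shilnikov and Turaev \cite{GST} and Kaloshin \cite{Ka}. There it concerns the total number of periodic points of a diffeomorphism, whose algebraic number cannot change. The proof of Theorem C is in the spirit of kneading theory \cite{MT}.

\section{Preliminaries on Witt vectors}

We recall why $\Log$ is well defined. Let $D$ be the derivation $g\mapsto\nu(g)g$ of the Novikov ring with real coefficients. The map $U\mapsto\operatorname{tr}(U^{-1}DU)$, projected to conjugacy classes, is a homomorphism on $GL(\Lambda)$. Keep only the classes $c\in\Gamma$ and divide the coefficient of $c$ by $\nu(c)$. The resulting homomorphism kills $\pm G$ and equals $\Log$ on Witt vectors.

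\subsection{The kernel of the logarithm}

\begin{prop}\label{p:comm}
Let $h_1,\dots,h_d$ generate $G$. For every Witt vector $w$ with $\Log(w)=0$ there are Witt vectors $x_1,\dots,x_d$ such that
$$w=\prod_{i=1}^dh_ix_ih_i^{-1}x_i^{-1}.$$
\end{prop}

\begin{proof}
Choose $\delta>0$ with $w\in1+\Lambda_\delta$. For $x\in(1+\Lambda_\delta)^d$ denote the product above by $P(x)$. Then $P(x)\in1+\Lambda_\delta$ and $\Log(P(x))=0$. Suppose that $w-P(x)\in\Lambda_{n\delta}$; for $n=1$ this holds with $x=(1,\dots,1)$. Let $r\in\Z G$ be the part of $w-P(x)$ supported in
$$G_n=\{g\mid n\delta\leq\nu(g)<(n+1)\delta\}.$$
We have $P(x)^{-1}w\equiv1+r$ modulo $\Lambda_{(n+1)\delta}$. The logarithm of the left side vanishes, and $r^2\in\Lambda_{(n+1)\delta}$. Hence $\{r\}=0$.

So $r$ is an integral combination of elements $hgh^{-1}-g$ with $g\in G_n$ and $h\in G$. The set $G_n$ is invariant under conjugation. Writing each $h$ as a word in the generators and telescoping, we get
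$$r=\sum_i\,(h_iy_ih_i^{-1}-y_i)$$
with $y_i\in\Z G$ supported in $G_n$. Modulo $\Lambda_{(n+1)\delta}$ we have $(x_i+y_i)^{-1}\equiv x_i^{-1}-y_i$, and therefore $P(x+y)\equiv P(x)+r\equiv w$. We replace $x$ by $x+y$ and continue. The corrections tend to zero, so they converge to an exact solution.
\end{proof}

\subsection{A normal form}

Choose a representative $g_c$ of each class $c\in\Gamma$.

\begin{coro}\label{c:normal}
The homomorphism $\Log$ is injective on $\Wb$, and the map
$$\widehat{\Z\Gamma}\to\Wb,\qquad\sum e_c\,c\mapsto\prod(1-g_c)^{e_c}$$
is an isomorphism. If $\Log(w)$ vanishes on all classes of action less than $\ell$, then its coefficients at the classes of action $\ell$ are integers.
\end{coro}

\begin{proof}
Injectivity follows from Proposition \ref{p:comm}, because commutators vanish in $K_1$. Suppose that $w\equiv1+\sum r_gg$ modulo $\Lambda_{(n+1)\delta}$, where $g$ runs over $G_n$. Then $w\prod(1-g)^{r_g}\in1+\Lambda_{(n+1)\delta}$. Repeating this step, we see that every Witt vector satisfies
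$$\Log(w)=\sum_ce_c\,\Log(1-g_c)\qquad\text{for some }\sum e_c\,c\in\widehat{\Z\Gamma}.$$
If $\ell$ is the least action of a class with $e_c\neq0$, the right side begins with $-\sum_{\nu(c)=\ell}e_c\,c$. This proves the uniqueness of the $e_c$ and the last assertion. The isomorphism now follows from the injectivity of $\Log$.
\end{proof}

\section{Proof of Theorem A}

The first two assertions follow from Corollary \ref{c:normal} and Theorem \ref{t:sch}. Let $v$ be Kupka--Smale. It has finitely many closed orbits below any given action, so the product \eqref{f:euler} converges to a Witt vector $w$. The $n$-fold cover of a prime orbit $\gamma$ has sign $(-1)^{u(\gamma)}o(\gamma)^n$. Hence
\begin{equation}\label{f:logeuler}
\Log(w)=\sum_{\gamma\ \mathrm{prime}}(-1)^{u(\gamma)}\sum_{n\geq1}\frac{o(\gamma)^n}n\{g_\gamma^n\}=\eta(-v).
\end{equation}
By Theorem \ref{t:sch}, the elements $w$ and $\tau(v)$ of $\Wb$ have the same logarithm. They are therefore equal. \qed

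\section{$C^\infty$-perturbations of gradients}

Subsection \ref{su:stab} collects standard facts about gradients. The rest of the section introduces flat loops and establishes the two operations on them which are needed for Theorem B.

\subsection{Compactness, stability and genericity}\label{su:stab}

Fix a Morse form $\omega$ and an $\omega$-gradient $v_0$. After rescaling the standard coordinates, choose disjoint boxes $B_q=\{|x|\leq1,\ |y|\leq1\}$ about the zeros $q$, and let $B$ be their union. Let $\VV$ be the set of $\omega$-gradients which equal $v_0$ on $B$, with the $C^\infty$ topology. It is an open subset of an affine Fr\'echet space.

A \emph{connection} is a non-constant trajectory which converges to a zero at each end. A \emph{cycle} is a closed chain of connections. Along a transverse connection the index of the zero strictly decreases.

We call $v\in\VV$ \emph{$\ell$-stable} if it has no cycle of action $\leq\ell$ and $\det(1-P)\neq0$ for all closed orbits of action $\leq\ell$. We call it \emph{$\ell$-regular} if all its connections of action $\leq\ell$ are transverse and all its closed orbits of action $\leq\ell$ are hyperbolic. An $\ell$-regular gradient is $\ell$-stable. A subscript $\leq\ell$ will denote the part of a series supported in $\{\nu\leq\ell\}$.

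\begin{lemm}\label{l:std}
\begin{enumerate}
\item A segment of a trajectory with action $a$ has length at most $C(a+1)$. The constant $C$ is locally uniform in $v\in\VV$.
\item Let $v_j\to v$, and let $\gamma_j$ be closed orbits or cycles of $v_j$ with action $\leq\ell$. Then a subsequence converges to a closed orbit or a cycle of $v$ in the same free homotopy class. Likewise, connections of action $\leq\ell$ subconverge to chains of connections.
\item An $\ell$-stable gradient has finitely many closed orbits of action $\leq\ell$, so that $\eta(-v)_{\leq\ell}$ is defined by \eqref{f:eta}. Both $\ell$-stability and $\ell$-regularity are open conditions, and $\eta(-v)_{\leq\ell}$ is locally constant on the set of $\ell$-stable gradients.
\item Let $K\supset B$ be closed. Every $v\in\VV$ is a limit of gradients $v'$ which equal $v$ on $K$ and for which all connections and closed orbits not contained in $K$ are transverse, respectively hyperbolic.
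\end{enumerate}
\end{lemm}

\begin{proof}
Outside the boxes of half the size we have $|v|\leq C\omega(v)$. A passage through a box $B_q$ has bounded length, and a complete passage which meets the smaller box has action bounded below. This gives (1). Part (2) follows from (1) and the Arzel\`a--Ascoli theorem; it is the usual compactness by broken trajectories (compare \cite{Hu,BH}). Part (3) follows from (2), the implicit function theorem for closed orbits, and the $\lambda$-lemma for connections near a chain of transverse connections.

Part (4) is the Kupka--Smale theorem \cite[Chapter 3]{PM}. Its proof perturbs the field only near one point of each orbit to be treated, and this point can be taken outside $K$. One applies that proof to the orbits which meet a compact subset of $M\setminus K$, and exhausts $M\setminus K$ by such subsets.
\end{proof}

\subsection{Flat loops}

From now on in this section $m\geq4$, and the base point $p$ is a zero of index $2$. In $B_p$ we regard $x$ as a complex number, and the flow is $\dot x=x$, $\dot y=-y$. Trajectories leave $B_p$ through the face $\Sigma^-=\{|x|=1\}$, which has coordinates $(\theta,y)$ with $x=e^{i\theta}$. They enter through the face $\Sigma^+=\{|y|=1\}$, which has coordinates $(x,\phi)$ with $\phi\in S^{m-3}$. The passage through $B_p$ is the map
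\begin{equation}\label{f:pass}
(x,\phi)\mapsto(\arg x,\ |x|\,\phi),\qquad x\neq0 .
\end{equation}

A \emph{loop} is a connection from $p$ to $p$. It has a class in $G$. A loop leaves $B_p$ for the first time at a point $(\theta_0,0)\in\Sigma^-$ and enters it for the last time at a point $(0,\phi_0)\in\Sigma^+$. Following the nearby trajectories between these two points, we get its \emph{holonomy}
$$H(\theta,y)=\big(X(\theta,y),\Phi(\theta,y)\big),$$
a diffeomorphism from a neighborhood of $(\theta_0,0)$ in $\Sigma^-$ to an open subset of $\Sigma^+$.

\begin{defi}
The loop is \emph{flat} if $X(\theta,0)=0$ for all $\theta$ near $\theta_0$.
\end{defi}

A flat loop thus belongs to an arc of flat loops, all in the same class.

We shall modify holonomies as follows. Let $J$ be a short closed arc about $\theta_0$, and let $\delta$ be small. The trajectory segments which define $H$ on $J\times\{|y|\leq\delta\}$ form an embedded flow box, which we call a \emph{tube}. Choose a slab of the tube outside $B$. Let $\psi$ be a diffeomorphism close to the identity and supported in the interior of $J\times\{|y|\leq\delta\}$. By changing $v$ in the slab only, we can replace $H$ by $H\circ\psi$, and the change tends to zero in $C^\infty$ as $\psi\to\mathrm{id}$. In particular, let $\beta:J\to\C$ be $C^\infty$-small and supported in the interior of $J$. Then we can replace $X(\theta,y)$ by $X(\theta,y)+\beta(\theta)$ for $|y|\leq\delta/2$, without changing $\Phi$.

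Given finitely many distinct loops, we always take their tubes so thin that the slab of each one misses the tubes of the others. Modifying one holonomy then does not affect the others.

\subsection{Multiplication of flat loops}

\begin{prop}\label{p:mult}
Let $\RR$ be a finite family of flat loops of $v\in\VV$, and let $a,b\in G$ be the classes of two members of $\RR$, not necessarily distinct. Arbitrarily close to $v$ there is a gradient which still has the members of $\RR$ as flat loops and also has a flat loop in the class $ab$.
\end{prop}

\begin{proof}
Since flat loops come in arcs, there are two distinct flat loops outside $\RR$ in the classes $a$ and $b$. Let $\theta_1,\theta_2$ be their exit angles, let $H_j=(X_j,\Phi_j)$ be their holonomies, and put $\alpha=\theta_2-\theta_1$.

Add to $X_1$ a function which equals $\epsilon e^{i(\theta+\alpha)}$ near $\theta_1$. For $\theta$ near $\theta_1$, the trajectory of $(\theta,0)$ now enters $B_p$ at $(\epsilon e^{i(\theta+\alpha)},\Phi_1(\theta,0))$. By \eqref{f:pass} it leaves $B_p$ again at $(\theta+\alpha,\epsilon\Phi_1(\theta,0))$. Next replace $H_2$ by $H_2\circ\psi$, where
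$$\psi(\theta,y)=\big(\theta,\ y-\epsilon\,\Phi_1(\theta-\alpha,0)\big)$$
on a fixed neighborhood of $(\theta_2,0)$. The same trajectory then arrives at the point $H_2(\theta+\alpha,0)$, which lies in $\{x=0\}$. We have obtained a flat loop in the class $ab$. The cut-off functions can be chosen independently of $\epsilon$, so both perturbations tend to zero with $\epsilon$.
\end{proof}

\subsection{From flat loops to closed orbits}

\begin{prop}\label{p:slide}
Suppose that $v\in\VV$ has flat loops of action $\ell$ in distinct conjugacy classes $c_1,\dots,c_r$, and a finite family $\RR$ of flat loops of action greater than $\ell$. Let $\UU$ be a neighborhood of $v$. Then there is a Witt vector $w'$ with the following property. For all integers $k_1,\dots,k_r$ there is an $\ell$-regular gradient $\hat v\in\UU$ which has the members of $\RR$ as flat loops and satisfies
$$\eta(-\hat v)_{\leq\ell}=\Log(w')_{\leq\ell}+\sum_ik_ic_i .$$
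\end{prop}

\begin{proof}
We call the $r$ loops of action $\ell$ \emph{active}. Steps 1, 2 and 4 are carried out for each active loop in its own tube, so we omit the index $i$ there. All perturbations are small enough to stay in the interior of $\UU$.

\emph{Step 1: the equation of closed orbits.} Take $J$ so short that $X(\theta,0)=0$ on $J$, and put
$$E_0(\theta)=e^{i\theta}-\pr_yX(\theta,0)\,\Phi(\theta,0)\in\C .$$
Adding to $X$ a small term which is linear in $y$ (and cut off) preserves flatness. In this way we arrange that $E_0(\theta_0)\neq0$. We shorten $J$ so that $E_0\neq0$ on $J$.

Suppose now that $X$ is replaced by $X+\beta(\theta)$. By \eqref{f:pass}, the closed orbits which follow the tube once and pass close to $p$ correspond to the solutions of
\begin{equation}\label{f:sys}
\rho e^{i\theta}=X(\theta,y)+\beta(\theta),\qquad y=\rho\,\Phi(\theta,y)
\end{equation}
with small $\rho>0$. For small $|\rho|$, the second equation has a unique small solution $y=Y(\theta,\rho)=\rho\,\Phi(\theta,0)+O(\rho^2)$. We can write
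$$\rho e^{i\theta}-X(\theta,Y(\theta,\rho))=\rho\,E_0(\theta)E(\theta,\rho),$$
where $E$ is smooth and $E(\theta,0)=1$. Choose $\rho_0>0$ such that $|E-1|<1/2$ for $\theta\in J$ and $0\leq\rho\leq\rho_0$. The system \eqref{f:sys} becomes
\begin{equation}\label{f:red}
\rho\,E(\theta,\rho)-\beta(\theta)/E_0(\theta)=0 .
\end{equation}

The sign $\varepsilon$ of such a closed orbit equals the sign of the Jacobian of the left side of \eqref{f:red} with respect to $(\rho,\theta)$. To see this, consider the Jacobian of the whole system \eqref{f:sys} with respect to $(\rho,\theta,y)$, at a solution. Write the first equation in polar coordinates and eliminate $\rho=|X+\beta|$; this leaves the matrix $1-P$. Eliminating $y$ instead leaves \eqref{f:red} multiplied by $E_0$. In both eliminations the discarded block has positive determinant, and multiplication by $E_0$ preserves orientation.

\emph{Step 2: isolating an arc of loops.} Choose closed arcs $J_0\subset\operatorname{Int}J_1$ and $J_1\subset\operatorname{Int}J$, with $J_0$ of positive length. Choose a small function $b\geq0$, supported in $\operatorname{Int}J$, which vanishes on $J_0$ and is positive on $J_1\setminus J_0$. Perturb the gradient with $\beta=-bE_0$. The loops which follow the tube over $J_1$ once are now exactly those with $\theta\in J_0$. From now on these are the active loops. Since $\operatorname{Re}E>0$, equation \eqref{f:red} has no solution with $0<\rho\leq\rho_0$. Hence there is no closed orbit close to an active loop traversed once.

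\emph{Step 3: general position elsewhere.} Let $K_0$ be the union of $B$, the members of $\RR$ and the active loops. Every connection or closed orbit has a point outside $B$. If it lies in $K_0$, it is therefore a member of $\RR$ or an active loop. Let $K$ be a sufficiently small closed neighborhood of $K_0$. By Lemma \ref{l:std}(2), every connection or closed orbit of action $\leq\ell$ contained in $K$ is close to a single active loop. By Step 2, it is then itself an active loop.

Apply Lemma \ref{l:std}(4) to $K$, and call the result $v'$. All connections of $v'$ of action $\leq\ell$, except the active loops, are transverse and so decrease the index. Hence the only cycles of action $\leq\ell$ are the active loops. The closed orbits of action $\leq\ell$ are hyperbolic and do not accumulate at these cycles, so they are finite in number. Let $w'$ be the finite product \eqref{f:euler} over the prime ones. By the computation \eqref{f:logeuler}, their contribution to the eta function up to action $\ell$ is $\Log(w')_{\leq\ell}$. The gradient $v'$ does not depend on $k_1,\dots,k_r$.

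\emph{Step 4: creating closed orbits.} The set $K$ contains a tube over an arc $J_2\subset J_1$ with $J_0\subset\operatorname{Int}J_2$. Given $k\in\Z$, choose a smooth monotone function $a:J_0\to\R$ which equals $\pi$ near the initial point and $\pi-2\pi k$ near the end point, and which has $a'\neq0$ wherever $a\in2\pi\Z$. Let $z$ be a smooth function supported in $\operatorname{Int}J_2$, equal to $e^{ia}$ on $J_0$, and real and non-positive outside $J_0$. Perturb $v'$ in this tube so that $\beta$ becomes
$$\beta=(-b+\epsilon z)E_0 .$$
Call the result $v''$. For fixed $k$ it tends to $v'$ as $\epsilon\to0$.

The function $\beta$ has no zero on $J_2$, so no loop follows the tube over $J_2$ once. For $\theta\in J_2\setminus J_0$, equation \eqref{f:red} still has no solution with $0<\rho\leq\rho_0$. For $\theta\in J_0$, put $\rho=\epsilon s$. The equation becomes
$$s\,E(\theta,\epsilon s)-e^{ia(\theta)}=0,$$
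and it forces $2/3\leq s\leq2$. At $\epsilon=0$ it has exactly $|k|$ solutions, given by $s=1$ and $a(\theta)\in2\pi\Z$. The Jacobian at each of them is $-a'(\theta)$, which has the sign of $k$. So for small $\epsilon>0$ we obtain exactly $|k|$ closed orbits. They are prime and non-degenerate, they lie in the class of the active loop, and each has the sign of $k$.

By Lemma \ref{l:std}(2), for small $\epsilon$ every cycle or closed orbit of $v''$ of action $\leq\ell$ is close to a closed orbit of $v'$ or to an active loop. Hence $v''$ has no such cycle, and its closed orbits of action $\leq\ell$ are the continuations of those of $v'$ together with the new ones. Thus $v''$ is $\ell$-stable and has the required eta function up to action $\ell$.

\emph{Step 5: regularity.} Let $K'$ be a small closed neighborhood of the union of $B$ and the members of $\RR$. As in Step 3, it contains no connection or closed orbit of $v''$ of action $\leq\ell$. Lemma \ref{l:std}(4), applied to $K'$, gives an $\ell$-regular gradient $\hat v$ close to $v''$ which keeps $\RR$. By Lemma \ref{l:std}(3), the eta function is unchanged up to action $\ell$.
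\end{proof}

\section{Proof of Theorem B}

We prove parts (1) and (2) here. Part (3) is deduced from Theorem C in Subsection \ref{su:end}.

\subsection{The torsion is of finite type}

Choose $R$ such that every point of $M$ can be joined to the base point by a path whose length and absolute action are at most $R$. A closed orbit of action at least $2R+1$ can be cut into segments with actions between $2R+1$ and $4R+2$. Close up each segment to a based loop by means of these paths. The based loops have action at least $1$, and they have bounded length by Lemma \ref{l:std}(1). They therefore represent finitely many elements of $G$. Add representatives of the finitely many closed orbits of smaller action, and let $\Pi$ be the semigroup generated by all these elements. Then every $g_\gamma$ can be chosen in $\Pi$, and the product \eqref{f:euler} is supported on $\Pi$. This proves part (1). \qed

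\subsection{The initial gradient}

Let $m\geq4$, and let $g_1,\dots,g_d$ generate $\Pi$, with $\nu(g_i)>0$. We need a gradient with flat loops in the classes $g_i$ and with no recurrence in classes that we cannot control.

\begin{prop}\label{p:model}
There are a Morse form $\omega\in\xi$, a zero $p$ of index $2$ and an $\omega$-gradient $v_0$ with the following properties.
\begin{enumerate}
\item The gradient $v_0$ has flat loops at $p$ in the classes $g_1,\dots,g_d$.
\item For every $v\in\VV$ close to $v_0$, the conjugacy class of every closed orbit of $v$ meets $\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
We first make a local model. Choose a box $B_p$ about the base point. Near it put $v=(-x,y)$ and $\omega=\kappa\,d(|y|^2-|x|^2)$, where $0<2\kappa<\min\nu(g_i)$. Choose disjoint embedded arcs $\alpha_i$ outside $B_p$, going from points $(\theta_i,0)\in\Sigma^-$ to points $(0,\phi_i)\in\Sigma^+$. We require that $\alpha_i$ prolongs the two radial trajectories and forms with them a loop in the class $g_i$.

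Extend $-v$ to a neighborhood of $\alpha_i$ as a flow box along $\alpha_i$. Its holonomy can be any germ of a diffeomorphism in the appropriate orientation class. Since $\dim S^{m-3}\geq1$, we can choose a germ which maps an arc of $\{y=0\}$ into $\{x=0\}$. The loop is then flat. Extend $\omega$ along the flow box as a closed form with $\omega(v)>0$, in such a way that $\alpha_i$ has action $\nu(g_i)-2\kappa$. The whole loop then has action $\nu(g_i)$.

Let $N$ be a smooth regular neighborhood of $B_p\cup\bigcup\alpha_i$ inside the domain of the model. It is a ball with $d$ handles of index $1$. Near the midpoint of $\alpha_i$ we may assume that there are coordinates $(s,z)$ in which $\omega=ds$, the field $v$ is a positive multiple of $\pr_s$, and $N=\{|z|\leq1\}$. Let $D_i=N\cap\{s=0\}$ be the cocore of the handle.

Choose a Morse function $\chi$ on $M$ such that $0$ is a regular value, $N=\{\chi\leq0\}$, and $\chi=|z|^2-1$ near $\pr D_i$. The model form has the same periods on $N$ as $\xi$. It therefore extends from a neighborhood of $N$ to a closed form $\omega_1\in\xi$ which vanishes near the critical points of $\chi$ outside $N$. Let $\delta>0$ be small. Choose a non-decreasing function $\lambda$ with $\lambda'=0$ on $]-\infty,-2\delta]$ and $\lambda'=1$ on $[-\delta,\infty[$, and put
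$$\omega=\omega_1+C\,d(\lambda\circ\chi).$$

On $\{\chi\leq-2\delta\}$ this is the model form. On $\{\chi\geq-\delta\}$, a fixed gradient of $\chi$ is an $\omega$-gradient once $C$ is large. Near $D_i$ we have $\omega=ds+C\lambda'(\chi)\,d|z|^2$. There the field $\pr_s+\lambda'(\chi)\,z\cdot\pr_z$ is positive on $\omega$ and on $ds$, and it is positive on $d\chi$ where $\chi\geq-\delta$. The remaining zeros of $\omega$ lie in $\{-2\delta<\chi<-\delta\}$, away from the discs $D_i$. We make them non-degenerate by adding a small exact form supported near them.

A partition of unity now gives an $\omega$-gradient $v_0$ which agrees with the model near $B_p\cup\bigcup\alpha_i$ and satisfies
$$d\chi(v_0)>0\ \text{ on }\{\chi\geq0\}\text{ away from the zeros},\qquad ds(v_0)>0\ \text{ on each }D_i .$$
These inequalities persist for $v\in\VV$ close to $v_0$. The first one, applied at a maximum of $\chi$ on a closed orbit, shows that the orbit lies inside $N$. By the second one, the orbit crosses each $D_i$ only in the direction of $\alpha_i$. As $N\setminus\bigcup D_i$ is simply connected, the orbit is freely homotopic to a positive word in the $g_i$. The word is not empty, because the action is positive.
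\end{proof}

\subsection{Realization of a given Witt vector}

Take $\omega$ and $v_0$ from Proposition \ref{p:model}, and let $w$ be a Witt vector supported on $\Pi$. The series $\Log(w)$ is supported on the conjugacy classes which meet $\Pi$. The semigroup $\Pi$ has finitely many elements below any given action. So the values of $\nu$ on $\Pi$ form a sequence $\ell_1<\ell_2<\cdots$ tending to infinity. Put $\ell_0=0$ and
$$\Pi_n=\{g\in\Pi\mid\nu(g)>\ell_n\}.$$
This semigroup is finitely generated. Indeed, a word of action greater than $2\ell_n+\max\nu(g_i)$ is a product of two words in $\Pi_n$: cut off the shortest initial subword of action greater than $\ell_n$.

Fix a complete metric on the affine space containing $\VV$. Let $\UU_0\subset\VV$ be an arbitrarily small closed ball about $v_0$ on which property (2) of Proposition \ref{p:model} holds. We construct gradients $v_n$ and closed balls $\UU_n\subset\UU_{n-1}$ about them, with radii tending to zero, such that:
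\begin{enumerate}
\item[(a)] every $v\in\UU_n$ is $\ell_n$-regular and satisfies $\eta(-v)_{\leq\ell_n}=\Log(w)_{\leq\ell_n}$;
\item[(b)] $v_n$ has a finite family of flat loops whose classes generate $\Pi_n$.
\end{enumerate}
Both conditions hold for $n=0$.

Suppose that they hold for $n$, and put $\ell=\ell_{n+1}$. Let $c_1,\dots,c_r$ be the conjugacy classes of action $\ell$ which meet $\Pi$. Finitely many applications of Proposition \ref{p:mult} give a gradient in the interior of $\UU_n$ which has a flat loop in each class $c_i$, and also a finite family $\RR$ of flat loops whose classes generate $\Pi_{n+1}$. Apply Proposition \ref{p:slide}, with $\UU$ the interior of $\UU_n$, and let $w'$ be the Witt vector it provides.

Taking all $k_i=0$, we see that $\Log(w')_{\leq\ell}$ is the truncated eta function of a gradient in $\UU_n$. It is therefore supported on classes which meet $\Pi$, and it agrees with $\Log(w)$ up to action $\ell_n$. Hence $\Log(w{w'}^{-1})$ vanishes below action $\ell$. By Corollary \ref{c:normal},
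$$\Log(w)_{\leq\ell}=\Log(w')_{\leq\ell}+\sum_ik_ic_i$$
for some integers $k_i$. Let $v_{n+1}$ be the gradient which Proposition \ref{p:slide} gives for these integers. It satisfies (b). By Lemma \ref{l:std}(3), condition (a) holds on a small ball $\UU_{n+1}\subset\UU_n$ about it.

The balls $\UU_n$ have a common point $v$. This is a $C^\infty$ gradient which is $\ell_n$-regular for every $n$, so it is Kupka--Smale. By (a) we have $\eta(-v)=\Log(w)$. Theorem \ref{t:sch} and the injectivity of $\Log$ now give $\tau(v)=w$ in $\Wb$. This proves part (2). \qed

\subsection{Proof of Corollary \ref{c:main}}

Choose $g\in G$ with $\nu(g)=1$, and let $\Pi$ be the semigroup it generates. The form $\omega$ of part (2) has integral periods, so $\omega=df$ for a Morse map $f:M\to S^1$. Given $Z\in1+t\Z[[t]]$, choose $v$ with $\tau(v)=Z(g)$. Then $\eta(-v)=\Log(Z(g))$, so $\zeta_L(-v)=Z$. Since $Z$ is arbitrary, the first assertion follows.

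Suppose that $H_*(\bar M;\Q)$ is finite-dimensional. Then both complexes in \eqref{f:phi} become acyclic over $\Q((t))$. By Theorem A, $\zeta_L(-v)$ is the quotient of their torsions, up to a factor $\pm t^j$. The torsion of the simplicial complex is a rational function. The Laurent series with positive radius of convergence form a field. So if all incidence coefficients had positive radius of convergence, the same would be true of $\zeta_L(-v)$. This fails for $Z=\sum_{n\geq0}n!\,t^n$. \qed

\section{Proof of Theorem C}

We work in $\bar M$, with a lift $F:\bar M\to\R$ of $f$ and the deck transformation $t$ such that $F(tx)=F(x)-1$. For a $k$-chain $c$ in general position put
$$I(c)=\sum_{\ind p=k}\big(c\cdot A(p)\big)\,p,$$
where $p$ runs over the critical points of $F$. Over $\Z((t))$ the map \eqref{f:phi} is $\sigma\mapsto I(\sigma)$.

We shall show that, for a suitable triangulation, all matrix entries of the Novikov differential $\pr$ and of $\varphi$ lie in $\FF$. This suffices. The mapping cone of $\varphi$ is then a based acyclic complex over the field $\FF$, so its torsion lies in $\FF$. By Theorem A, this torsion is $\pm t^j\zeta_L(-v)$ when $v$ is Kupka--Smale.

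\subsection{Reduction to curves in surfaces}\label{su:reduce}

An incidence coefficient $n(q,p)$ with $\ind q=1$ or $\ind p=m-1$ counts at most two trajectories, so it is a Laurent polynomial. If $\dim\sigma$ is $0$ or $m$, then $I(\sigma)$ is a finite sum. This settles the case $m=1$. Let $m$ be $2$ or $3$.

Changing $f$ slightly, but not $v$, we may assume that the critical values of $F$ are distinct. Choose a decreasing sequence of regular values $a_j$, $j\in\Z$, with $a_{j+r}=a_j-1$, such that each slab $W_j=F^{-1}([a_{j+1},a_j])$ contains at most one critical point. Put $V_j=F^{-1}(a_j)$. All choices below are made $t$-equivariantly. The trajectory through a non-critical point of $W_j$ meets $V_j$ or $V_{j+1}$. So the point has a neighborhood which projects along the flow into a coordinate disc of one of these levels, and this projection preserves $I$.

Choose a triangulation of $M$ whose $(m-1)$-skeleton avoids the critical points. Subdivide this skeleton so finely that each piece lies in a neighborhood of the kind just described. After a small generic isotopy, all simplices and all pieces are transverse to the ascending manifolds. For $m=3$ we may also assume that the edges of the pieces are nowhere tangent to $v$, since such a tangency has codimension $2$. These edges then project to regular arcs.

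We shall use the following fact: the winding number of a closed piecewise regular plane curve about any point is bounded in terms of its total curvature $\kappa$, corners included. Indeed, the number of local extrema of a linear function on the curve has mean value $\kappa/\pi$ over all directions \cite{Mi}. So some line through the point meets the curve at most $\kappa/\pi$ times.

Let $\sigma$ be a piece of dimension $m-1$, and let $\ind q=m-1$. Apart from $q$, the manifold $A(q)$ consists of two trajectories, and each of them meets a given level at most once. The coefficient of $q$ in $I(\sigma)$ is thus a sum of at most two local degrees of the projection of $\sigma$. For $m=2$ such a degree is $0$ or $\pm1$. For $m=3$ it is a winding number of the projection of $\pr\sigma$, which is a fixed curve. So $I(\sigma)$ has bounded coefficients.

This settles the case $m=2$. For $m=3$ it remains to treat $\pr q$ with $\ind q=2$, and $I(c)$ for the arcs $c\subset V_j$ obtained by projecting the edges.

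\subsection{Curves of bounded complexity}

Let $Q_j\subset V_j$ be the countable set of points which lie on ascending manifolds of critical points of index $2$. Each such critical point contributes at most two points to $Q_j$. A point of $V_j$ is \emph{free} if it lies on no $A(p)$ with $\ind p\in\{1,2\}$. Almost every point is free.

An \emph{admissible chain} in $V_j$ is a finite integral combination $c$ of smooth regular arcs, which misses $Q_j$ and whose boundary consists of free points. Its \emph{complexity} $\|c\|$ is the sum over these arcs, counted with the absolute values of their multiplicities, of
$$1+\text{length}+\text{total curvature}.$$
If $\ind p=1$, transversality implies that $A(p)\cap V_j$ is a closed cooriented curve in the complement of a finite subset of $Q_j$. So $I(c)$ is defined homologically for every admissible $c$.

A small circle about a point of $Q_j\cap A(q)$ flows down to a curve parallel to the descending circle of $q$. Hence its intersection number with $A(p)$ is $\pm n(q,p)$, with a sign independent of $p$. It follows that a closed admissible curve $c$ in a coordinate disc satisfies
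\begin{equation}\label{f:wind}
I(c)=\sum_q\ \sum_{b\in Q_j\cap A(q)}\pm\operatorname{wind}(c,b)\,\pr q ,
\end{equation}
where points $b$ outside the disc contribute zero.

Let $S_j^+\subset V_j$ and $S_j^-\subset V_{j+1}$ be the ascending and descending spheres of the critical point in $W_j$; they are empty if there is no such point. Fix a fine triangulation $T_j$ of $V_j$ with free vertices and with admissible edges transverse to $S_j^+$.

\begin{lemm}\label{l:tame}
There is a constant $C$ with the following property. If $c$ is an admissible chain in $V_j$ whose boundary consists of vertices of $T_j$, then
$$I(c)=\sum_em_e\,I(e)+\sum_qd_q\,\pr q,\qquad |m_e|,\ |d_q|\leq C\|c\| .$$
Here $e$ runs over the edges of $T_j$, and $q$ runs over the critical points of index $2$ below $V_j$.
\end{lemm}

\begin{proof}
Cut $c$ into at most $C\|c\|$ short arcs. Join each end point of these arcs to a nearby vertex by two short geodesic segments. Choose their common point generically, so that the path misses $Q_j$. If the end point is a vertex, use the constant path.

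Each short arc $\alpha$, together with its two joining paths and an edge path, forms a closed curve $c_\alpha$ in a disc of a fixed finite atlas. Its total curvature in this disc is at most $C\|\alpha\|$. The joining paths cancel in the sum of the $c_\alpha$. So $c-\sum c_\alpha$ is an edge chain with coefficients at most $C\|c\|$. Now apply \eqref{f:wind} and the bound on winding numbers to each $c_\alpha$.
\end{proof}

\subsection{Descent through a slab}

The flow gives a diffeomorphism
$$h:V_j\setminus S_j^+\to V_{j+1}\setminus S_j^-,$$
which preserves free points. Let $k$ be the index of the critical point in $W_j$. If $k=0$, then $S_j^+$ is a component of $V_j$ on which $I$ vanishes, and we let $h$ send everything in this component to zero. If $k=3$, then $S_j^+$ is empty.

If $k$ is $1$ or $2$, one of the spheres $S_j^\pm$ is a circle and the other is a pair of points. By the standard form of $v$, each of them has a punctured neighborhood consisting of two copies of $]0,1]\times S^1$, and $h$ is the identity in these coordinates. Near the circle they are product coordinates, and near the two points they are polar coordinates.

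For $k=1$ the two points of $S_j^-$ are free, by transversality. An edge $e$ of $T_j$ may then cross $S^+_j$. We define $he$ by cutting $e$ at the crossings and completing the images of the pieces by the points of $S_j^-$. This is an admissible chain, and
\begin{equation}\label{f:desc}
I(e)=(e\cdot S_j^+)\,p+I(he),
\end{equation}
where $p$ is the critical point in $W_j$. In all other cases $I(e)=I(he)$.

\begin{lemm}\label{l:paths}
For each free point $x\in V_j$ one can choose an admissible path $\gamma_x$ from a vertex of $T_j$ to $x$, such that $I(\gamma_x)=I(h\gamma_x)$ and the complexities of $\gamma_x$ and $h\gamma_x$ are bounded independently of $x$.
\end{lemm}

\begin{proof}
Suppose that $k\notin\{1,2\}$, or that $x$ is outside a fixed small neighborhood of $S_j^+$. Then we take two short geodesic segments. Otherwise $x$ lies in a copy of $]0,1]\times S^1$. We start at a vertex in the same copy and take two segments which are straight in these coordinates, each turning by at most $2\pi$ about $S^1$. Such segments have bounded length and total curvature in product coordinates. The same is true in polar coordinates, where they are radial segments, circular arcs or arcs of Archimedean spirals. In each case a generic choice of the middle point makes the path miss $Q_j$. For $k\neq0$ the path does not meet $S_j^+$, so in all cases $I(\gamma_x)=I(h\gamma_x)$.
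\end{proof}

\subsection{A finite linear system}

Let $Y_{j+1}\subset V_{j+1}$ consist of the images under $h$ of the vertices of $T_j$, together with the two points of $S_j^-$ if $k=1$. The \emph{basic elements of depth $j$} are the following elements of the Novikov complex:
\begin{itemize}
\item $I(e)$, for the edges $e$ of $T_j$;
\item $I(\gamma_y)$, for $y\in Y_j$;
\item $\pr q$, if $W_j$ contains a critical point $q$ of index $2$.
\end{itemize}
There are finitely many of each depth, and multiplication by $t$ raises the depth by $r$.

Let $x\in V_j$ be free, and let $o$ be the initial vertex of $\gamma_x$. The chain $h\gamma_x+\gamma_{ho}-\gamma_{hx}$ has bounded complexity, and its boundary consists of vertices. By Lemma \ref{l:tame}, the difference $I(\gamma_x)-I(\gamma_{hx})$ is a combination of basic elements of depth greater than $j$, with coefficients bounded independently of $x$ and $j$. Sum these relations along the trajectory of $x$. The remainder $I(\gamma_{h^nx})$ is supported below $V_{j+n}$, so it tends to zero. We obtain:
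\begin{enumerate}
\item[(i)] $I(\gamma_x)$ is a combination of basic elements of depths $i>j$, with coefficients $O(i-j)$.
\end{enumerate}
Given any admissible chain $c$ in $V_j$, we can move its boundary to the vertices by adding finitely many paths $\pm\gamma_x$. Lemma \ref{l:tame} and (i) then give:
\begin{enumerate}
\item[(ii)] $I(c)$ is a combination of basic elements of depths $i\geq j$, with coefficients $O(i-j+1)$.
\end{enumerate}

Apply (i) to $I(\gamma_y)$. Apply (ii) in $V_{j+1}$ to the chain $he$ in \eqref{f:desc}, and to $\pr q=\pm I(S_j^-)$ when $k=2$. We find that each basic element of depth $j$ is a multiple of a critical point of index $1$, plus a combination of basic elements of strictly greater depth whose coefficients grow at most linearly.

Let $\mathbf x$ be the column of the basic elements of depths $0,\dots,r-1$, ordered by depth. Our relations say that
$$\mathbf x=\mathbf b+\mathbf K\,\mathbf x .$$
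The entries of $\mathbf b$ are integral multiples of critical points, and $\mathbf K$ is a square matrix over $\PP$ whose constant term is strictly triangular. Hence $\det(1-\mathbf K)\in1+t\PP$. By Cramer's rule, all basic elements have their coordinates in $\FF$. In particular this holds for $\pr q$, and by (ii) it holds for $I(c)$ for every admissible $c$. In view of Subsection \ref{su:reduce}, Theorem C is proved. \qed

\subsection{End of the proof of Theorem B}\label{su:end}

Let $m\leq3$. Choose $g\in G$ with $\nu(g)>0$, and put $w=\sum_{n\geq0}n!\,g^n$. This element is of finite type. Suppose that $w=\tau(v)$ for a Kupka--Smale gradient of a Morse form $\omega\in\xi$. Then $\eta(-v)=\Log(w)$.

Add to $\omega$ a small closed form which vanishes near the zeros, so that the class becomes rational, $v$ remains a gradient, and the action of $g$ remains positive. A positive multiple of the new form is $df$, for a Morse map $f:M\to S^1$ in an indivisible class. Under the corresponding substitution $g$ goes to $t^k$ with $k\geq1$. The series $\eta(-v)$ depends only on $v$, so
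$$\zeta_L(-v)=\sum_{n\geq0}n!\,t^{kn}.$$
This contradicts Theorem C, and part (3) of Theorem B is proved. \qed

\end{document}
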